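\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\Lhat}{\widehat{\mathcal L}}
\newcommand{\rsum}{\sideset{}{^{\mathrm{reg}}}\sum}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Sym}{Sym}
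\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\begin{center}
{\LARGE The enhanced polylogarithm conjecture for imaginary\\[3pt]
quadratic fields and its integral refinement\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The enhanced polylogarithm conjecture of Zagier--Gangl and Sato expresses
complex lifts of the partial zeta values of an imaginary quadratic field
through polylogarithms, modulo $(2\pi i)^m\QQ$. Sato recently proved it in
weight $m=2$. We prove it in every weight and for every conductor. We also
prove an integral refinement, which is new already in weight two. After
smoothing by auxiliary primes, the enhanced zeta values are defined modulo
$(2\pi i)^m\ZZ$. To this precision they are the regulators of the conjugates
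of a single class in the integral motivic cohomology of the ray class field,
and this class is trivial at the auxiliary primes. In weight two this is an
identity for the extended Bloch group, torsion included.
\end{abstract}

\section{Introduction}

This article is about the complex-valued form of Zagier's polylogarithm
conjecture \cite{Zagier} for the partial zeta functions of an imaginary
quadratic field.

Weight one shows what can be expected. By Kronecker's limit formula, the
derivative of a partial zeta function at $s=0$ is, for a nontrivial
conductor, a rational multiple of $\log|\varepsilon|$ with $\varepsilon$
algebraic. Complex multiplication improves this in two ways. First, it gives
an analytic formula for $\log\varepsilon$ and not only for its real part.
Second, after smoothing by auxiliary primes, no rational factor and no
undetermined root of unity remain. The value of a theta function itself lies
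in the ray class field, obeys the reciprocity law, and is congruent to $1$
modulo the auxiliary primes. We establish both improvements in all weights.

The ordinary values at negative integers were related to $K$-theory by
Deninger \cite{Deninger}, and to dilogarithms in weight two by Levin
\cite{Levin}. Zagier and Gangl \cite[\S\S4 and 7]{ZG} lifted the partial zeta
values of ideal classes, and the polylogarithms on Bloch groups, to
$\CC/(2\pi i)^m\QQ$, and conjectured that the two lifts match. Sato extended
the construction and the conjecture to ray classes
\cite[Conjecture~4.1]{Sato1}, and proved the conjecture for $m=2$, with
rational coefficients, in \cite{Sato2}. In higher weight there is the further
difficulty of representing $K$-theory classes by classical polylogarithms.
This was done in weight three by Goncharov \cite{Goncharov} and in weight four
by Goncharov and Rudenko \cite{GR}. In arbitrary weight, Kupers, Rudenko and
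Sierra \cite{KRS} obtained representations by multiple polylogarithms.

Let $K\subset\CC$ be imaginary quadratic, $\ff$ a nonzero integral ideal,
$F\subset\CC$ the ray class field modulo $\ff$, and $G=\Gal(F/K)$. As in
\cite{Sato2}, we identify the ray class group with $G$ by sending a prime to
the inverse of its arithmetic Frobenius. Write $\ZZ(j)=(2\pi i)^j\ZZ$, and
similarly $\QQ(j)$ and $\RR(j)$. For $m\ge2$ and $\gamma\in G$, let
$\Lambda_1(1-m,\gamma)\in\CC/\QQ(1)$ be Sato's enhanced partial zeta value.
Let $\Lhat_m:\mathcal B_m(F)_\QQ\to\CC/\QQ(m)$ be the enhanced polylogarithm.
The definitions are recalled in \S\ref{sec:def} and \S\ref{sec:enh}.

\begin{theorem}\label{thm:A}
Let $m\ge2$. For each $\gamma\in G$, let $\lambda_\gamma$ be any complex number
representing $\Lambda_1(1-m,\gamma)$. There is an element
$\xi=\sum_in_i[z_i]$ of $\mathcal B_m(F)_\QQ$ such that the classes
$\xi_\sigma=\sigma^{-1}\xi$ satisfy $\gamma^{-1}\xi_\sigma=\xi_{\sigma\gamma}$ and
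\begin{equation}\label{eq:A}
 \Lhat_m(\gamma^{-1}\xi_\sigma)=(2\pi i)^{m-1}\Lambda_1(1-m,\sigma\gamma)
 \quad\text{in }\CC/\QQ(m)
\end{equation}
for all $\sigma,\gamma\in G$. The class of $\xi$ is unique. Its representative
can be chosen so that all conjugates of the $z_i$ lie in the open unit disc and
\begin{equation}\label{eq:exact}
 \sum_in_i\Li_m(\gamma^{-1}z_i)=(2\pi i)^{m-1}\lambda_\gamma
 \quad\text{in }\CC\qquad(\gamma\in G).
\end{equation}
\end{theorem}

Formula \eqref{eq:A} is the enhanced polylogarithm conjecture. For $m=2$ it is
the identity of \cite[Theorem~1.1]{Sato2}.

To state the integral refinement, let $T$ be a finite set of at least two prime
ideals of $K$ whose norms are distinct prime numbers not dividing $6N(\ff)$.
Let $w$ be the number of units of $K$ congruent to $1$ modulo $\ff$. In
Section~\ref{sec:zeta} we define, as a partial derivative of an entire Shintani
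L-function, a value $\Lambda_T(1-m,\gamma)\in\CC/\ZZ(1)$ with
\begin{equation}\label{eq:smooth}
 \Lambda_T(1-m,\gamma)\equiv w\sum_{\mathfrak d\mid\prod_{\fc\in T}\fc}
 \mu(\mathfrak d)N(\mathfrak d)^m\Lambda_1(1-m,\gamma[\mathfrak d]^{-1})
 \pmod{\QQ(1)}.
\end{equation}
The motivic cohomology group $H^1(F,\ZZ(m))=\mathrm{CH}^m(F,2m-1)$ has a
regulator $R$ with values in $\CC/\ZZ(m)$. We call a class \emph{trivial at
$T$} if its image in $H^1(F_{\mathfrak P},\ZZ_p(m))$ is zero for all primes
$\mathfrak P$ of $F$ above $T$ and all $p$ prime to $\mathfrak P$. This is the
analogue of the congruence $\varepsilon\equiv1\pmod{\mathfrak P}$.

\begin{theorem}\label{thm:B}
For every $m\ge2$, there is a unique class $\xi_T\in H^1(F,\ZZ(m))$ which is
trivial at $T$ and satisfies
\[
 R(\gamma^{-1}\xi_T)=(2\pi i)^{m-1}\Lambda_T(1-m,\gamma)
 \quad\text{in }\CC/\ZZ(m)\qquad(\gamma\in G).
\]
\end{theorem}

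The classes trivial at $T$ form a torsion-free group, so $\xi_T$ is already
determined by the ordinary zeta values. The theorem asserts that this class
exists with no denominator, and it determines the remaining component of each
regulator as a point of the circle $\RR(m)/\ZZ(m)$. No prime is inverted.

In weight two, let $\widehat{\mathcal B}(F)$ be the extended Bloch group of
Neumann and Zickert \cite{Zickert}. Let $\widehat R$ be its regulator, given on
flattenings by
$[z;2a,2b]\mapsto\Li_2(z)+\frac12(\log z+2\pi ia)(\log(1-z)-2\pi ib)-\pi^2/6$.

\begin{corollary}\label{cor:C}
There is $\beta_T\in\widehat{\mathcal B}(F)$ such that
$\widehat R(\gamma^{-1}\beta_T)=2\pi i\Lambda_T(-1,\gamma)$ in
$\CC/4\pi^2\ZZ$ for all $\gamma\in G$.
\end{corollary}

We use Zagier's inductive definition of the higher Bloch groups, in which
relations are defined by the vanishing of polylogarithms. We make no claim on
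the separate conjecture that these relations come from functional equations;
formula \eqref{eq:exact} does not depend on any such convention. Unlike
\cite{Sato2}, our proof gives no closed formula for the $z_i$. It also gives no
bound for the denominators of the $n_i$, which is why Theorem~\ref{thm:B} is
stated in motivic cohomology.

The proofs run as follows. When the lattice varies, the smoothed derivative
becomes an Eichler integral with integral monodromy. It therefore defines a
torsor on a modular curve. Modulo prime powers, we identify this torsor with
one built from roots of modular units, which gives it a Galois action.
Rationally, it comes from Beilinson's Eisenstein symbol. At a CM point the two
descriptions combine to give an integral class with known regulator.
Eichler integrals are the starting point of \cite{ZG}, and the contraction of
an Eisenstein class with CM cycles is used in \cite{Deninger,Sato2}. The
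smoothing is that of Cassou-Nogu\`es \cite{CN}; see \cite{CDG} for its effect on
Shintani cocycles. The twisted Kummer classes are Soul\'e's \cite{Soule}, and
Kings \cite{Kings} identified them with \'etale Eisenstein classes. We need
such an identification for torsors together with their Betti lattices, as
Deligne \cite{Deligne} obtained for cyclotomic units.

To pass to polylogarithms we argue by duality. If some value were missed,
then $\Li_m(z)$ could be expressed on $F$ through lower polylogarithms and
possibly discontinuous polynomials in the multiplicative classes of $z$ and
$1-z$. We test such an identity on $z=a/c$, where $a+b=c$ and $a,b$ are
products of many primes. The circle method shows that any few of these primes
are almost independent, and this rules the identity out.

Section~\ref{sec:zeta} treats the analytic side, and Section~\ref{sec:eis}
constructs the integral class over an auxiliary field. Section~\ref{sec:bloch},
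which is independent of these two, produces elements of the Bloch group. The
descent to $F$ and the proofs of the theorems are in Section~\ref{sec:descent}.

\section{The smoothed partial zeta value as an Eichler integral}\label{sec:zeta}

In this section we define $\Lambda_T$ and express it through a holomorphic
function on the upper half-plane $\mathfrak H$
(Proposition~\ref{prop:eichler} and Corollary~\ref{cor:value}). Put $k=m-1$ and
$n=2k$.

\subsection{Definitions}\label{sec:def}

Let $A$ be a ray class and $\fa\in A^{-1}$ an integral ideal prime to $\ff$.
Choose $x_0\in\fa$ with $x_0\equiv1\pmod\ff$, and let $\phi_\fa$ be the
characteristic function of $x_0+\fa\ff$. We write $\Log$ for the logarithm with
imaginary part in $[0,2\pi)$. For $0\ne v\in\fa$, fix $\log v$ and put
$\log x=\log v+\Log(x/v)$. The Shintani L-function of a periodic function
$\phi$ on $\fa$ is the meromorphic continuation of
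\[
 \mathscr L(s_1,s_2;\phi,v)=\sum_{0\ne x\in\fa}\phi(x)
 \exp\bigl(-s_1\log x-s_2\overline{\log x}\bigr).
\]
By \cite[\S2]{Sato1}, see also \cite[\S2.1]{Sato2}, the limit in
\[
 \Lambda_1(-k,A)=\frac1{wN(\fa)^k}\lim_{s\to-k}
 \frac{\partial\mathscr L}{\partial s_1}(s,s;\phi_\fa,v)
\]
exists, and the right side depends only on $A$ modulo $\QQ(1)$. Put
\[
 \phi_T=\phi_\fa\prod_{\fc\in T}\bigl(1-N(\fc)1_{\fa\fc}\bigr).
\]
Call $v\in\fa$ \emph{admissible} if $v\notin\fa\fc$ for all $\fc\in T$. The
directions of admissible vectors are dense. For admissible $v$ we shall see that
$\mathscr L(s_1,s_2;\phi_T,v)$ is entire, and we define
\begin{equation}\label{eq:LT}
 \Lambda_T(-k,A)=\frac1{N(\fa)^k}
 \frac{\partial\mathscr L}{\partial s_1}(-k,-k;\phi_T,v)\pmod{\ZZ(1)}.
\end{equation}
Since $\phi_\fa1_{\fa\mathfrak d}=\phi_{\fa\mathfrak d}$, expanding the product
gives \eqref{eq:smooth}.

\subsection{Regularized sums}

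Let $M\simeq\ZZ^2$, let $M'\subset M$ have prime index $c\ge5$, and put
$\chi=1-c1_{M'}$. Let $\phi':M\to\ZZ$ be periodic modulo $N'M$, where
$c\nmid N'$. A \emph{sector} is a set $C=z+\RR_{>0}v_1+\RR_{\ge0}v_2$ with
$z\in M_\RR$ and independent $v_1,v_2\in M\setminus M'$. A function $g$ is
\emph{tame} on $C$ if it is smooth on the convex hull of $C\cap M$ and
satisfies there $\partial^\alpha g=O((1+|x|)^{B-|\alpha|})$ for some $B\ge0$
and all $\alpha$. For $\omega\in C_c^\infty(M_\RR)$ equal to $1$ near $0$, put
\[
 \rsum_x\phi'(x)\chi(x)g(x)=\lim_{t\to0+}\sum_x\phi'(x)\chi(x)g(x)\omega(tx).
\]

\begin{lemma}\label{lem:reg}
\textup{(a)} If $g$ is tame on $C$, the regularized sum over $C\cap M$ exists.
It is independent of $\omega$ and is unchanged if $\omega(tx)$ is replaced by
$\omega(t(x+a))$. It is bounded linearly in terms of finitely many of the
constants in the tameness estimates. It is holomorphic in holomorphic
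parameters for which these estimates are locally uniform, and may be
differentiated termwise.

\textup{(b)} If $g$ is a polynomial and $\phi'g$ maps $M$ into $e\ZZ$, this sum
lies in $e\ZZ[1/c]$.

\textup{(c)} If $g$ is a polynomial, the regularized sum over all of $M$ is zero.

\textup{(d)} For $x\in M$ and $v\in M\setminus M'$, the regularized sum of
$\chi$ over $x+\ZZ_{\ge0}v$ is an integer.
\end{lemma}

\begin{proof}
We may assume $v_1,v_2\in N'M$. Then $C\cap M$ is a finite disjoint union of sets
$x+\ZZ_{\ge0}v_1+\ZZ_{\ge0}v_2$, on each of which $\phi'$ is constant. Also
$-\chi$ is the sum of the nontrivial characters of $M/M'$. So we must treat sums
$\sum\zeta_1^{j_1}\zeta_2^{j_2}h(j_1,j_2)$ with $\zeta_1,\zeta_2$ primitive $c$th
roots of unity. For finitely supported $h$,
\[
 \sum_{j\ge0}\zeta^jh(j)=\frac{h(0)}{1-\zeta}
 +\frac\zeta{1-\zeta}\sum_{j\ge0}\zeta^j\bigl(h(j+1)-h(j)\bigr).
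\]
Apply this $J>B+2$ times in each variable. We obtain finitely many values of
$h$, with coefficients in $\ZZ[\zeta_1,1/c]$, and series of differences of $h$ of
order at least $J$. The functions $g(x)\omega(t(x+a))$ are tame uniformly in
$0<t\le1$. By dominated convergence, the limit is the same expression formed with
$g$, and this proves (a). For a polynomial and large $J$ the series vanish. The
total lies in $e\ZZ[\zeta_1,1/c]$ and is Galois invariant, which gives (b).
Assertion (c) follows from Poisson summation, since $\phi'\chi$ is periodic of
mean zero. In (d), let $0\le j_0<c$ satisfy $x+j_0v\in M'$. The Euler--Maclaurin
formula gives the value $\frac12-c(\frac12-\frac{j_0}c)=j_0-\frac{c-1}2$.
\end{proof}

\subsection{Variation of the lattice}

Now let $M=\fa$. For each $\fc\in T$, the function $\phi_T$ has the form
$\phi'\chi$ with
\[
 c=N(\fc),\qquad M'=\fa\fc,\qquad N'=N/c,\qquad\text{where }
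 N=N(\ff)\prod_{\fc'\in T}N(\fc').
\]
Lemma~\ref{lem:reg}(a) shows that $\mathscr L(s_1,s_2;\phi_T,v)$ is entire and
is given everywhere by the regularized sum.

Choose a basis $(\omega_1,\omega_2)$ of $\fa$ with
$\tau_0=\omega_2/\omega_1\in\mathfrak H$. For $x=x_1\omega_1+x_2\omega_2$ and
$\tau\in\mathfrak H$, put $x_\tau=x_1+x_2\tau$. Let $\Gamma\subset\mathrm{SL}(M)$
be the principal congruence subgroup of level $N$. It preserves $\phi_T$ and
admissibility. It acts on $\mathfrak H$ by the rule that
$(\delta x)_{\delta\tau}/x_\tau$ is independent of $x$, for $\delta\in\Gamma$.
Let $\mathcal P$ be the group of forms of degree $n$ in $x_1,x_2$ with integer
coefficients, and put $\cV=\Hom(\mathcal P,\ZZ(1))$. For admissible $v$, define a
holomorphic map $\Theta_v:\mathfrak H\to\cV_\CC=\Hom(\mathcal P,\CC)$ by
\[
 \Theta_v(\tau)(g)=\rsum_{0\ne x\in M}\phi_T(x)g(x)\Log(x_\tau/v_\tau).
\]
Let $[v,v')$ be the half-open angular region that runs counterclockwise from
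$v$ to $v'$.

\begin{proposition}\label{prop:eichler}
For admissible $v,v'$ and $\delta\in\Gamma$, we have
$\Theta_{\delta v}(\delta\tau)=\delta\Theta_v(\tau)$ and
\begin{equation}\label{eq:jump}
 (\Theta_{v'}-\Theta_v)(g)=2\pi i\rsum_{x\in[v,v')}\phi_T(x)g(x)\in\ZZ(1).
\end{equation}
Moreover $d\Theta_v(g)=f(\tau)g(-\tau,1)\,d\tau$, where $f$ is a modular form of
weight $n+2$ for $\Gamma$, holomorphic at the cusps.
\end{proposition}

\begin{proof}
The first formula follows by substituting $\delta x$ for $x$. Next,
\[
 \Log(x_\tau/v'_\tau)=\Log(x_\tau/v_\tau)-\Log(v'_\tau/v_\tau)+2\pi i\,1_{[v,v')}(x).
\]
The constant term contributes zero by Lemma~\ref{lem:reg}(c), because $g(0)=0$.
This gives the equality in \eqref{eq:jump}. By Lemma~\ref{lem:reg}(b), the sum
lies in $\ZZ[1/N(\fc)]$ for every $\fc\in T$. As $|T|\ge2$, it is an integer.

Termwise differentiation and Lemma~\ref{lem:reg}(c) show that
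$\partial_\tau\Theta_v(g)$ is the regularized sum of $\phi_T(x)g(x)x_2/x_\tau$.
The form $g(x)-g(-\tau,1)x_2^n$ is divisible by $x_\tau$, so it contributes zero.
Hence the last formula holds with
\[
 f(\tau)=\rsum_{x\ne0}\phi_T(x)\,x_2^{n+1}/x_\tau .
\]
The form $d\Theta_v$ is independent of $v$, hence $\Gamma$-equivariant, and so
$f$ has weight $n+2$. Since $|x_\tau|\gg|x|\im\tau/(1+|\tau|)$,
Lemma~\ref{lem:reg}(a) bounds $f$ by a polynomial in $|\tau|$ and $1/\im\tau$.
Thus $f$ is holomorphic at every cusp.
\end{proof}

\begin{corollary}\label{cor:value}
Let $q(x)=|x|^2/N(\fa)$, an integral quadratic form on $M$. Then
\[
 \Lambda_T(-k,A)=-\Theta_v(\tau_0)(q^k)\quad\text{in }\CC/\ZZ(1),
\]
and this value does not depend on $v$, $\log v$ or $\fa$.
\end{corollary}

\begin{proof}
Differentiate termwise in \eqref{eq:LT}. The term containing $\log v$ vanishes by
Lemma~\ref{lem:reg}(c). Independence of $v$ is \eqref{eq:jump}. Another choice of
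ideal is $\alpha\fa$ with $\alpha\equiv1\pmod\ff$, and multiplication by $\alpha$
transports $\phi_T$, $q$ and the admissible vectors.
\end{proof}

\subsection{The theta function}

Let $E'$ be an elliptic curve over a base scheme and $C\subset E'$ a subgroup of
prime order $c\ge5$. There is a unique function $\theta$ with divisor $C-c[0]$
such that $[2]_*\theta=[3]_*\theta=\theta$, where $[a]_*$ is the norm under
multiplication by $a$; compare \cite[Proposition~1.3 and \S15.4]{Kato}. Indeed, if
$h$ has this divisor locally on the base, then $[a]_*h=u_ah$ with units $u_a$ of
the base. As the two norms commute, $u_2^8=u_3^3$, and $\theta=u_2^{-3}u_3h$ is a
solution. The ratio $u$ of two solutions satisfies $u^3=u^8=1$. In particular,
$\theta$ is compatible with base change.

\begin{lemma}\label{lem:theta}
Let $M'\subset M\subset\CC$ be lattices with $[M:M']=c$, let $E'=\CC/M'$ and
$C=M/M'$, and let $v\in M\setminus M'$. For $z\notin M$,
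\[
 \theta(z)=\exp\rsum_{x\in M}\chi(x)\Log\frac{z+x}v .
\]
\end{lemma}

\begin{proof}
Call the right side $\Pi(z)$. By Lemma~\ref{lem:reg}(a) it is $M'$-periodic.
Near a point $z_0$, continue each logarithm with $x\ne-z_0$ analytically from
$z_0$. The regularized sum of these branches is holomorphic. They differ from
$\Log$ by $\pm2\pi i$ on finitely many points and finitely many lattice half-lines
of direction $v$, and agree with it elsewhere. By Lemma~\ref{lem:reg}(d), this
does not affect the exponential. So $\Pi$ is meromorphic with divisor $C-c[0]$.

Let $a\in\{2,3\}$. As $y$ runs over representatives of $M'/aM'$ and $x$ over $M$,
the element $y+ax$ runs once over $M$, and $\chi(y+ax)=\chi(x)$. Hence
$\prod_y\Pi((z+y)/a)=\Pi(z)$, since the term $\log a$ contributes zero by
Lemma~\ref{lem:reg}(c). Therefore $\Pi=\theta$.
\end{proof}

\section{An Eisenstein class and its integral structure}\label{sec:eis}

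In this section we construct an integral motivic class with regulator
$(2\pi i)^k\Lambda_T(-k,A)$ over an auxiliary number field, and we describe its
\'etale realizations (Proposition~\ref{prop:class}).

\subsection{Integral classes and torsors}

Let $L\subset\CC$ be a number field. We use two standard facts.

First, $H^1(L,\ZZ(m))$ is finitely generated, and for every prime $p$ the cycle map
induces an isomorphism
\begin{equation}\label{eq:cl}
 \cl_p:H^1(L,\ZZ(m))\otimes\ZZ_p\xrightarrow{\ \sim\ }H^1(L,\ZZ_p(m)).
\end{equation}
This follows from the theorems of Quillen, Soul\'e and Rost--Voevodsky; see
\cite{GL}, \cite[\S2]{Kolster} and \cite[Chapter~VI]{Weibel}. Since
$H^0(L,\ZZ_p(m))=0$, restriction to a finite Galois extension identifies
$H^1(L,\ZZ(m))$ with the Galois invariants of the group over that extension.

Second, the realization of $\eta\in H^1(L,\QQ(m))$ is an extension
$0\to\QQ(m)\to W\to\QQ\to0$ of mixed Hodge structures, with an action of
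$\Gal(\overline L/L)$ on each $W\otimes\QQ_p$ \cite{Huber}. Let $P_\eta\subset W$
be the fiber over $1$, and let $e_0$ be the unique point of $F^0W_\CC$ over $1$.
The \emph{period} of a $\ZZ(m)$-orbit $P\subset P_\eta$ is
$e_0-P\in\CC/\ZZ(m)$. Call $P$ \emph{stable} if $P+\ZZ_p(m)$ is Galois stable for
every $p$. For a higher Chow cycle, $W$ is a subquotient of the cohomology of the
complement of its support, relative to the faces \cite{Bloch,Scholl}. This
construction works with coefficients $\ZZ$ and $\ZZ_p$. It attaches to an
integral lift $\xi$ of $\eta$ a stable orbit $P(\xi)$. The period of $P(\xi)$ is
$R(\xi)$, and the class of the torsor $P(\xi)+\ZZ_p(m)$ is $\cl_p(\xi)$. We fix
the signs of $R$ and $\cl_p$ by this description.

\begin{lemma}\label{lem:orbit}
Every stable orbit $P\subset P_\eta$ equals $P(\xi)$ for a lift
$\xi\in H^1(L,\ZZ(m))$ of $\eta$.
\end{lemma}

\begin{proof}
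The class of $P+\ZZ_p(m)$ lifts $\cl_p(\eta)$ to $H^1(L,\ZZ_p(m))$. By
\eqref{eq:cl} and finite generation, there is a lift $\xi$ of $\eta$ having these
classes for all $p$. So there is a Galois equivariant isomorphism of torsors
$P+\ZZ_p(m)\to P(\xi)+\ZZ_p(m)$. It is the translation by an element of
$\QQ_p(m)$. This element is Galois invariant, hence zero. Thus the difference
$P-P(\xi)\in\QQ(m)/\ZZ(m)$ has trivial $p$-part for every $p$.
\end{proof}

\subsection{Roots of modular units}\label{sec:kummer}

The curve $Y=\Gamma\backslash\mathfrak H$ carries the universal elliptic curve
$\mathcal E$ with full level $N$ structure. Its fibers are $\CC/M_\tau$, with
first homology $M$. Take $L\supset K(\mu_N)$ so large that the image $y$ of
$\tau_0$ is $L$-rational, and view $Y$ and $\mathcal E$ over $L$. The module $\cV$
is a local system on $Y(\CC)$, and $\cV\otimes\ZZ_p$ is a lisse sheaf on $Y$. By
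Proposition~\ref{prop:eichler}, the set of functions $\Theta_v+\cV$ is independent
of $v$ and stable under $\Gamma$. It defines a $\cV$-torsor $\mathcal T$ on
$Y(\CC)$.

Fix $p$, and choose $\fc\in T$ with $c=N(\fc)\ne p$. Write $\phi_T=\phi'\chi$ as
above. The sublattice $M'$ gives an isogeny $\mathcal E'\to\mathcal E$ over $Y$
with kernel $C$ of order $c$. Let $\theta$ be the function attached to
$(\mathcal E',C)$. For $j\ge1$, put $e=N'p^j$. A nonzero element $b$ of
$M'/eM'=M/eM$ is an \'etale local section of $\mathcal E'[e]$, and gives a unit
$u_b=\theta(b)$. Both $\phi'(b)$ and the evaluation map
$\mathrm{ev}_b:\mathcal P\to\ZZ/p^j$ are determined algebraically by $b$ and the
level structure. Let $\cK_j$ be the push-out of the torsor of families
$(t_b)_{b\ne0}$ with $t_b^{p^j}=u_b$ along the homomorphism
\[
 \prod_{b\ne0}\mu_{p^j}\longrightarrow\cV/p^j,\qquad
 (\zeta_b)\longmapsto\sum_{b\ne0}\phi'(b)\,\mathrm{ev}_b\otimes\zeta_b .
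\]
This is a $\cV/p^j$-torsor on $Y$, defined over $L$.

\begin{proposition}\label{prop:kummer}
The torsors $\cK_j$ form a projective system over $L$. Its limit $\cK$ is
isomorphic on $Y(\CC)$ to the $p$-adic completion of $\mathcal T$.
\end{proposition}

\begin{proof}
Represent $b$ by an element of $M'$. Then $\chi(b+ex)=\chi(x)$ for $x\in M$. By
Lemmas~\ref{lem:theta} and~\ref{lem:reg}(c),
\[
 l_{b,v}(\tau)=\rsum_{x\in b+eM}\chi(x)\Log(x_\tau/v_\tau)
\]
is a holomorphic logarithm of $u_b=\theta(b_\tau/e)$. It is the sum of the
$l_{b',v}$ over the classes $b'$ modulo $pe$ above $b$. Hence
$u_b=\prod u_{b'}$, and $t_b=\prod t_{b'}^{\,p}$ defines a map
$\cK_{j+1}\to\cK_j$ over $L$. The classes $b'$ above $0$ play no part, because
$\mathrm{ev}_{b'}\equiv0\pmod{p^j}$ for them. The roots $\exp(p^{-j}l_{b,v})$
give compatible sections $t_v$ of the $\cK_j$ over $\mathfrak H$, and
$\delta\in\Gamma$ carries $t_v$ to $t_{\delta v}$.

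As in \eqref{eq:jump}, we have $l_{b,v'}-l_{b,v}=2\pi i\nu_b$, where $\nu_b$ is
the regularized sum of $\chi$ over $[v,v')\cap(b+eM)$. It is an integer, since
both sides compare logarithms of $u_b$. Apply Lemma~\ref{lem:reg}(b) to the
periodic function $\phi'1_{b+eM}$ and the polynomial $g-g(b)$, for every class $b$
including $b=0$. Summing over $b$ gives
\[
 \rsum_{x\in[v,v')}\phi_T(x)g(x)\equiv\sum_{b\ne0}\phi'(b)g(b)\nu_b\pmod{p^j}
 \qquad(g\in\mathcal P).
\]
This says that $t_{v'}-t_v\equiv\Theta_{v'}-\Theta_v\pmod{p^j}$. Therefore
$\Theta_v\mapsto t_v$ defines compatible $\Gamma$-equivariant isomorphisms
$\mathcal T/p^j\to\cK_j$.
\end{proof}

\subsection{Specialization at the CM point}

Let $E=\mathcal E_y$, so that $E(\CC)\simeq\CC/\fa$. Its endomorphisms are defined
over $L$. Write $\cO_K=\ZZ[\rho]$ with $\im\rho>0$. Then $2\pi i\,q(x)$ is, up to a
universal sign, the Weil pairing of $x$ and $\rho x$. Consequently
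\[
 \lambda:\cV_y\longrightarrow\ZZ(m),\qquad a\longmapsto(2\pi i)^ka(q^k),
\]
is a morphism of Hodge structures, and its completions are Galois equivariant.
Rationally, it is induced by an algebraic cycle of codimension $k$ on $E^n$, namely
a multiple of the product of $k$ copies of the difference of the graphs of $\rho$
and $\bar\rho$.

\begin{proposition}\label{prop:class}
There is $\xi(\fa)\in H^1(L,\ZZ(m))$ such that
$R(\xi(\fa))=(2\pi i)^k\Lambda_T(-k,A)$ in $\CC/\ZZ(m)$, and such that
$\cl_p(\xi(\fa))$ is the class of the torsor $\lambda_*\cK_y$, for every $p$ and
every choice of $\fc$ in \S\ref{sec:kummer}.
\end{proposition}

\begin{proof}
We have $\cV_\QQ\simeq\Sym^nH^1(n+1)$, where $H^1$ is the cohomology of the fibers
of $\mathcal E$. So $H^1(Y,\cV_\QQ)$ is the direct summand of
$H^{n+1}(\mathcal E^n,\QQ(n+1))$ cut out by the usual projector formed from
permutations and inversions of the factors. Its subspace $F^0$ consists of the
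classes of modular forms of weight $n+2$. The kernel of the residue map from
$H^1(Y,\cV_\QQ)$ to $\QQ^{\{\text{cusps}\}}$ is pure of weight $-n-1$. By
Beilinson's theorem on the Eisenstein symbol \cite{Beilinson,SS}, every element of
$\QQ^{\{\text{cusps}\}}$ is the residue of a class in the corresponding summand of
the motivic cohomology group $H^{n+1}_{\mathcal M}(\mathcal E^n,\QQ(n+1))$.

The class $[\mathcal T]$ is rational, and it lies in $F^0$ by
Proposition~\ref{prop:eichler}. Choose a motivic class $\mathrm{Eis}$ with the same
residues. Its Betti class differs from $[\mathcal T]$ by a rational class in $F^0$
of a pure Hodge structure of negative weight. So the two are equal.

As $H^0(Y,\cV_\QQ)=0$, there is an exact sequence of realizations
\begin{equation}\label{eq:rel}
 0\longrightarrow\cV_{y,\QQ}\xrightarrow{\ \partial\ }H^1(Y,y;\cV_\QQ)
 \longrightarrow H^1(Y,\cV_\QQ)\longrightarrow0 .
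\end{equation}
The complex $R\Gamma(Y,\cV_\QQ)$ is concentrated in degree one, and its restriction
map to $\cV_{y,\QQ}$ is the extension class of \eqref{eq:rel}, up to sign. By the
functoriality of realizations \cite{Huber}, the pull-back of \eqref{eq:rel} along
$[\mathcal T]$ is thus the realization of $\pm\mathrm{Eis}|_{E^n}$. Intersect this
class with the cycle inducing $\lambda$ and push forward to
$\operatorname{Spec}L$. We get $\eta\in H^1(L,\QQ(m))$, whose realization is the
push-out of that extension along $\lambda$.

In both the Betti and the \'etale theory, $H^1(Y,y;\cdot)$ classifies torsors on
the geometric curve together with a point above $y$. The pairs $(\mathcal T,t)$
with $t\in\mathcal T_y$ form a $\cV_y$-orbit over $[\mathcal T]$. Let
$P\subset P_\eta$ be the $\ZZ(m)$-orbit containing its image. By
Proposition~\ref{prop:kummer}, the $p$-adic closure of the $\cV_y$-orbit consists of
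the pairs $(\cK,t)$ with $t\in\cK_y$. Since $\cK$ is defined over $L$, an element
$\sigma\in\Gal(\overline L/L)$ sends $(\cK,t)$ to $(\cK,\sigma t)$. Hence $P$ is
stable, and $P+\ZZ_p(m)\simeq\lambda_*\cK_y$.

To find the period, identify $H^1(Y,y;\cV_\CC)$ with the space of $1$-cocycles on
$\Gamma$, with $(\partial a)(\delta)=a-\delta a$. The pair $(\mathcal T,\Theta_v)$
is the cocycle $\kappa(\delta)=\Theta_v(\delta\tau)-\delta\Theta_v(\tau)$. The point
of $F^0$ over $[\mathcal T]$ is the relative class of the logarithmic form
$d\Theta_v$. It is the cocycle
\[
 \delta\longmapsto\int_{\tau_0}^{\delta\tau_0}d\Theta_v
 =\kappa(\delta)-\bigl(\partial\Theta_v(\tau_0)\bigr)(\delta).
\]
So the period of $P$ is $-\lambda(\Theta_v(\tau_0))$, which equals
$(2\pi i)^k\Lambda_T(-k,A)$ by Corollary~\ref{cor:value}. Now apply
Lemma~\ref{lem:orbit}.
\end{proof}

\section{The enhanced polylogarithm and elements of the Bloch group}\label{sec:bloch}

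In this section we write regulators as sums of classical polylogarithms
(Proposition~\ref{prop:represent}). Here $F$ may be any totally complex number
field. Let $\sigma_1,\dots,\sigma_r$ represent its complex places, put $d=2r$, and
regard $F$ and its ring of integers $\cO$ as subsets of $\CC^r$. Put
$V=F^\times\otimes\QQ$, and write $\langle z\rangle$ for the class of $z$ in $V$.
Apart from $m$ and $R$, the notation of Sections~\ref{sec:zeta}
and~\ref{sec:eis} is not used.

\subsection{Comparison with the regulator}\label{sec:enh}

For $\xi=\sum n_i[z_i]\in\QQ[F\setminus\{0,1\}]$ and a function $P$ on $V$, put
$P\xi=\sum n_iP(\langle z_i\rangle)[z_i]$. Let $\mathcal L_j$ be Zagier's
single-valued polylogarithm. Following \cite{Zagier}, define for $j\ge2$
\begin{align*}
 \mathcal A_2&=\{\xi:\textstyle\sum n_i\langle z_i\rangle\wedge\langle1-z_i\rangle=0\},\\
 \mathcal C_j&=\{\xi\in\mathcal A_j:\mathcal L_j(\sigma_l\xi)=0\text{ for all }l\},\\
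 \mathcal A_{j+1}&=\{\xi:P\xi\in\mathcal C_j\text{ for all }P\in\Hom(V,\QQ)\},
\end{align*}
and $\mathcal B_j(F)_\QQ=\mathcal A_j/\mathcal C_j$. For $j=2$ this is the usual
rational Bloch group, by the theorems of Borel and Suslin. At a given complex
embedding, let $\ell:V\to\CC$ be a $\QQ$-linear lift of the logarithm modulo
$\QQ(1)$. The enhanced polylogarithm is the linear extension of
\begin{equation}\label{eq:Lhat}
 \Lhat_j(z)=\sum_{h=0}^{j-1}\frac{(-\ell(z))^h}{h!}\Li_{j-h}(z)
 +\frac{(-\ell(z))^{j-1}\ell(1-z)}{j!}\pmod{\QQ(j)}.
\end{equation}
The map in the next statement is due to Beilinson--Deligne \cite{BD}; see also
de Jeu \cite{deJeu}. We recall its construction in order to identify the complex
regulator.

\begin{proposition}\label{prop:BD}
For $j\ge2$ there is a linear map $\Phi:\mathcal A_j\to H^1(F,\QQ(j))$ with kernel
$\mathcal C_j$ such that $R(\sigma_l\Phi(\xi))=\Lhat_j(\sigma_l\xi)$ for all $l$
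and all choices of $\ell$. In particular, $\xi\in\mathcal A_j$ lies in
$\mathcal C_j$ if all its enhanced values vanish.
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the graded Hopf algebra of mixed Tate motives over $F$
\cite{DG}. Then $\mathcal H_1=V$, and the primitive part of $\mathcal H_j$ is
$H^1(F,\QQ(j))$. Put $x=\langle z\rangle$ and $x'=\langle1-z\rangle$. The motivic
polylogarithms of $z$ form a series $\mathsf L(t)=\sum_{j\ge1}\mathsf L_jt^j$ with
$\mathsf L_1=-x'$ and
$\Delta\mathsf L=\mathsf L\otimes e^{tx}+1\otimes\mathsf L$ \cite{BD}. Let
$\mathsf F_j(z)$ be the sum of $(-x)^{j-1}x'/j!$ and the coefficient of $t^j$ in
$\mathsf L(t)e^{-tx}$. Thus $\mathsf F_1=0$.

For $\xi\in\mathcal A_j$, the tensor $\sum n_ix_i^{\otimes(j-1)}\otimes x_i'$ is
totally symmetric. It follows that the reduced coproduct of $\mathsf F_j(\xi)$ is
\[
 \sum_{h=1}^{j-2}\sum_in_i\frac{(-x_i)^h}{h!}\otimes\mathsf F_{j-h}(z_i).
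\]
By induction on $j$ this vanishes, since $P\xi\in\mathcal C_{j-h}$ whenever $P$ is a
product of $h$ linear forms. So $\mathsf F_j(\xi)$ is primitive. It agrees with
$\mathsf L_j(\xi)$ modulo products, so its real regulators are the
$\mathcal L_j(\sigma_l\xi)$ up to a nonzero constant \cite{BD}. By Borel's theorem
\cite{Borel}, the regulators give an isomorphism
\begin{equation}\label{eq:Borel}
 H^1(F,\QQ(j))\otimes\RR\simeq(\CC/\RR(j))^r.
\end{equation}
Hence $\mathsf F_j(\xi)=0$ exactly when $\xi\in\mathcal C_j$.

At the given embedding, choose an isomorphism over $\QQ$ between the canonical and
the Betti fiber functors which is standard on the weight-graded pieces. Periods then
define a ring homomorphism $\mathrm{per}:\mathcal H\to\CC$. On primitive elements it
lifts $\pm R$, with a sign depending only on the weight. On $V$ it is a logarithm
lift $\ell$, and every lift arises in this way. From the period matrix of the
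polylogarithm,
\[
 \mathrm{per}\,\mathsf L(t)\in\sum_{j\ge1}\Li_j(z)t^j+e^{t\log z}\,\QQ[[2\pi it]].
\]
Multiplying by $e^{-t\ell(z)}$ shows that $\mathrm{per}\,\mathsf F_j(z)$ represents
\eqref{eq:Lhat}. We take $\Phi=\pm\mathsf F_j$.
\end{proof}

\subsection{An independence statement}

Put $U=\{x\in\CC^r:|x_l|<1,\ \im x_l>0\text{ for all }l\}$. The map
\[
 \mathbf y(x)=(\log|x_1|,\dots,\log|x_r|,\log|1-x_1|,\dots,\log|1-x_r|)
\]
is a real analytic diffeomorphism from $U$ onto an open subset of $\RR^{2r}$. By a
\emph{polynomial of degree at most $m$} on $V\times V$ we mean a sum of diagonals of
real-valued $\QQ$-multilinear maps in at most $m$ arguments. No continuity is
assumed.

\begin{proposition}\label{prop:indep}
Let $\mathbf f:U\to\RR^D$ be real analytic, with components linearly independent
over the ring of real polynomials in $\mathbf y(x)$. Let
$\mathbf Q:V\times V\to\RR^D$ have components that are polynomials of degree at most
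$m$. If
\begin{equation}\label{eq:relation}
 \mathbf f(z)\cdot\mathbf Q(\langle z\rangle,\langle1-z\rangle)=0
 \qquad\text{for all }z\in F\cap U,
\end{equation}
then $\mathbf Q$ has a zero.
\end{proposition}

We first set up the proof. Fix a closed cube $y^0+[0,\kappa]^{2r}$ in
$\mathbf y(U)$. For an integer $N$ and $s\in\{0,\dots,N\}^{2r}$, define $x(s)\in U$
by $\mathbf y(x(s))=y^0+\kappa s/N$. A \emph{large grid} is a product of $2r$
intervals of integers in $[0,N]$, each of length at least $N-m$. We fix
$N\ge2m+2$ with the following property:
\begin{itemize}
\item[$(*)$] if $\mathbf P:\RR^{2r}\to\RR^D$ is polynomial of degree at most $m$ in
each variable, and $\mathbf f(x(s))\cdot\mathbf P(s)=0$ on a large grid, then
$\mathbf P=0$.
\end{itemize}
Every large $N$ has this property. Indeed, the products of the components of
$\mathbf f$ with the relevant monomials in $\mathbf y$ are linearly independent on
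the cube, by analyticity. So their matrix of values at suitable points of the cube is
invertible. It stays invertible when the points are moved by $O(1/N)$ onto a rescaled
large grid.

Let $\delta>0$ be small, and let $H$ be large in terms of $\delta$. Normalize
Lebesgue measure so that $\cO$ has covolume one. For $1\le i\le2N$ and a
\emph{type} $\epsilon\in\{0,1\}^r$, choose a smooth probability density
$\rho_{i,\epsilon}$ on $\CC^r$, invariant under rotation of each coordinate and
supported where
\[
 \bigl|\log|t_l|-(y^0_{l'}+\kappa\epsilon_l)/N\bigr|\le\delta\qquad(1\le l\le r).
\]
Here $l'=l$ for $i\le N$ and $l'=r+l$ for $i>N$. Define independent random prime
elements $p_1,\dots,p_{2N}$ of $\cO$ as follows. Choose the type $\epsilon_i$
uniformly, and then choose $p_i$ with probability proportional to
$\rho_{i,\epsilon_i}(p_i/H)\log|N_{F/\QQ}p_i|$. For small $\delta$, the prime
determines its type. Let $\PP$ be the law of $p=(p_i)$, with expectation $\EE$, and
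write $p_I=(p_i)_{i\in I}$. Put
\[
 a=\prod_{i\le N}p_i,\qquad b=\prod_{i>N}p_i,\qquad
 \mathbf s=\Bigl(\sum_{i\le N}\epsilon_i,\ \sum_{i>N}\epsilon_i\Bigr),\qquad X=H^N.
\]
Constants implied by $O(\cdot)$ will not depend on $\delta$ or $H$. Those implied by
$\ll$ may depend on $\delta$.

\begin{lemma}\label{lem:count}
For small $\delta$ and large $H$, there are $c\in\cO$ and a probability measure
$\PP'$ on the support of $\PP$ with the following properties.

\textup{(a)} On the support of $\PP'$, we have $a+b=c$, $a/c\in U$, and
$a/c=x(\mathbf s)+O(\delta)$.

\textup{(b)} For $|I|\le2m$, the laws of $(\mathbf s,p_I)$ under $\PP'$ and $\PP$
differ by $O(\delta)$ in total variation.
\end{lemma}

\begin{proof}
Put $L=\log H$ and $e(t)=e^{2\pi it}$. Let $\mathcal D$ be the set of $c\in\cO$ with
$|\sigma_lc/X-1|<\delta$ for all $l$. Let $E_c$ be the event that $a+b=c$ and
$\im\sigma_la>0$ for all $l$. If $a+b=c\in\mathcal D$, then each coordinate of $a/c$
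is within $O(\delta)$ of the corresponding coordinate of $x(\mathbf s)$ or of its
conjugate. On $E_c$ the first alternative holds, so (a) holds on $E_c$. In Steps 1--3
we condition on the vector $\boldsymbol\epsilon$ of all types, and write
$\PP_{\boldsymbol\epsilon}$ for the resulting product measure.

\emph{Step 1: a model for products of primes.}
For $\theta\in\Hom(\cO,\RR/\ZZ)$, write $\widehat g(\theta)=\sum_Ag(A)e(\theta(A))$.
For $\vartheta$ of finite order, let $\mathfrak q$ be the largest ideal in its kernel,
and put $\alpha(\vartheta)=\mu(\mathfrak q)/\varphi(\mathfrak q)$. This is the mean of
$e(\vartheta(\cdot))$ over $(\cO/\mathfrak q)^\times$. Let $\Xi$ be the set of
$\vartheta$ with $N(\mathfrak q)\le L^{dC}$, for a constant $C$ to be chosen. Distinct
points of $\Xi$ have distance $\gg L^{-2dC}$, and
$\sum_\Xi\alpha(\vartheta)^2\ll L$.

Let $g$ be the law of a product $A$ of $j$ of the $p_i$, where $2\le j\le N$, and put
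$Y=H^j$. Let $\rho$ be the density of the corresponding product of independent
variables with densities $\rho_{i,\epsilon_i}$. Define
\[
 g^\sharp(A)=Y^{-d}\rho(A/Y)\sum_{\vartheta\in\Xi}\alpha(\vartheta)e(-\vartheta(A)).
\]
Each $A$ has $\ll1$ factorizations of this kind, so $g\ll L^NY^{-d}$. Together with
Poisson summation for $g^\sharp$, this gives
$\|g\|_2^2,\|g^\sharp\|_2^2\ll L^NY^{-d}$. Put $B=2N+2$. We claim that, for large $C$,
\begin{equation}\label{eq:model}
 \|\widehat g-\widehat{g^\sharp}\|_\infty\ll L^{-B}.
\end{equation}
By Poisson summation, $\widehat{g^\sharp}(\theta)$ equals
$\alpha(\vartheta)\widehat\rho(Y(\theta-\vartheta))$ up to $\ll L^{-B}$, where
$\vartheta\in\Xi$ is nearest to $\theta$. Call $\theta$ \emph{major} if it is within
$L^C/Y$ of a point of order at most $L^C$.

For major $\theta$ we use Mitsui's theorem \cite{Mitsui}, in the form stated in
\cite[\S1.2]{Kai}. It says that the prime elements in a convex set of size $\ll H$,
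weighted by $\log|N_{F/\QQ}|$, are equidistributed with respect to volume and among the
invertible classes modulo any ideal of norm at most a fixed power of $L$, with an error
$\ll H^dL^{-B'}$ for every $B'$. Apply it, with partial summation, to one prime at a
time. This gives the same approximation for $\widehat g(\theta)$.

If $\theta$ is not major, then $\widehat{g^\sharp}(\theta)\ll L^{-B}$, because either
$\alpha(\vartheta)\ll L^{-C/2}$ or $Y|\theta-\vartheta|>L^C$. It remains to show that
$|\widehat g(\theta)|>L^{-B}$ forces $\theta$ to be major. Let $e_1=1,e_2,\dots,e_d$ be
a basis of $\cO$, and write $A=pA'$ with $p$ one of the primes. Divide the range of $p$
into lines of direction $e_i$, and the range of $A'$ into lines of direction $1$. For
some pair of lines we obtain bounded sequences $u_s,v_t$ with
\[
 \Bigl|\sum_{|s|\ll H}\ \sum_{|t|\ll Y/H}u_sv_t\,e(\theta(e_i)st)\Bigr|\gg L^{-B-N}Y.
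\]
If $|\theta(e_i)-h/q|\le q^{-2}$ with $(h,q)=1$ and $q\le Y$, then Vinogradov's bilinear
estimate bounds the left side by $\ll YL(1/q+1/H+q/Y)^{1/2}$; see
\cite[Chapter~13]{IK}. Take $h/q$ from Dirichlet's theorem with $q\le Y/L^{C'}$, where
$C'=2(B+N+2)$. It follows that $q\le L^{C'}$ and $|\theta(e_i)-h/q|\le L^{C'}/Y$. This
holds for each $i$, so $\theta$ is major if $C\ge dC'$. This proves \eqref{eq:model}.

\emph{Step 2: fixing a few primes.}
Let $|I|\le2m$. Write $a=uA_1$ and $b=vA_2$, where $u$ and $v$ collect the factors with
index in $I$. Each $A_i$ has at least two factors; let $g_i$ and $Y_i$ be as in Step~1.
For real functions $h_i$ supported on elements of size $\ll Y_i$, with
$\|h_i\|_2^2\ll L^NY_i^{-d}$, put
\[
 (h_1\star h_2)(c)=\sum_{uA_1+vA_2=c}h_1(A_1)h_2(A_2),\qquad
 r_i(t)=\sum_Ah_i(A+t)h_i(A).
\]
If $u$ and $v$ are coprime, then
$\|h_1\star h_2\|_2^2=\sum_{t\in\cO}r_1(vt)r_2(ut)$. The term $t=0$ is
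$\ll L^{2N}(XH)^{-d}$, since $Y_1Y_2\ge XH$. A nonzero element of size $\ll Y_1$ is
divisible by $\ll1$ possible values of $v$, and each value has probability
$\ll L^N(X/Y_2)^{-d}$. Since $\|r_1\|_2\le\|\widehat h_1\|_\infty\|h_1\|_2$, we get
\[
 \EE_v\sum_{t\ne0}r_1(vt)^2\ll L^{2N}(X/Y_2)^{-d}Y_1^{-d}\|\widehat h_1\|_\infty^2,
\]
and symmetrically for $r_2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:bilinear}
 \EE_{u,v}\bigl[1_{(u,v)=1}\|h_1\star h_2\|_2^2\bigr]\ll
 L^{2N}X^{-d}\bigl(H^{-d}+\|\widehat h_1\|_\infty\|\widehat h_2\|_\infty\bigr).
\end{equation}

When $a+b\in\mathcal D$, the numbers $\im\sigma_la/X$ are bounded away from zero. So the
sign conditions in $E_c$ can be imposed by a smooth compactly supported weight
$\psi(A_1/Y_1)$. Moreover $\psi$ can be taken from a fixed finite family, according to
the approximate arguments of the coordinates of $u$. Thus
$\PP_{\boldsymbol\epsilon}(E_c\mid p_I)=(\psi g_1\star g_2)(c)$ for $c\in\mathcal D$.
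Multiplication by $\psi$ increases $\|\widehat h\|_\infty$ by at most a constant factor.
Apply \eqref{eq:bilinear} and \eqref{eq:model} to the pairs
$(\psi(g_1-g_1^\sharp),g_2)$ and $(\psi g_1^\sharp,g_2-g_2^\sharp)$. As
$|\mathcal D|\ll X^d$, we obtain
\begin{equation}\label{eq:L1}
 \EE_{u,v}\Bigl[1_{(u,v)=1}\sum_{c\in\mathcal D}\bigl|\PP_{\boldsymbol\epsilon}(E_c\mid p_I)
 -(\psi g_1^\sharp\star g_2^\sharp)(c)\bigr|\Bigr]\ll L^{-1}.
\end{equation}

\emph{Step 3: the main term.}
For coprime $u,v$, the solutions of $uA_1+vA_2=c$ are $(A_1^0+vt,A_2^0-ut)$ with
$t\in\cO$. The archimedean weights are smooth in $t$ on the scale $H^{N-|I|}\ge H$. By
Poisson summation in $t$, only the pairs $\vartheta_1,\vartheta_2\in\Xi$ with
$\vartheta_1(v\,\cdot)=\vartheta_2(u\,\cdot)$ contribute, up to a total error
$\ll X^{-d}H^{-1}$. As $uv$ is prime to all the ideals $\mathfrak q$ involved, these
pairs are $(\vartheta(u\,\cdot),\vartheta(v\,\cdot))$ with $\vartheta\in\Xi$. So, up to
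that error,
\[
 (\psi g_1^\sharp\star g_2^\sharp)(c)=X^{-d}\mathfrak S(c)\mathfrak J(c,p_I),\qquad
 \mathfrak S(c)=\sum_{\vartheta\in\Xi}\alpha(\vartheta)^2e(-\vartheta(c))\in\RR .
\]
The factor $\mathfrak J$ is described as follows. In $a/X$ and $b/X$, replace each
$p_i/H$ with $i\notin I$ by a continuous variable of density $\rho_{i,\epsilon_i}$, and
call the results $a',b'$. Then $\mathfrak J$ is the density of $a'+b'$ at $c/X$ on the
event that all $\im a'_l>0$.

The arguments of the $a'_l$ and $b'_l$ are uniform and independent, also conditionally on
the absolute values. Given the absolute values, the density in question is a constant
divided by the product, over $l$, of the areas of the triangles with sides
$|a'_l|$, $|b'_l|$, $|\sigma_lc/X|$. These sides are within $O(\delta)$ of those of the
nondegenerate triangle with vertices $0$, $1$, $x(\mathbf s)_l$. Hence
$\mathfrak J=\mathfrak J_{\boldsymbol\epsilon}(1+O(\delta))$, where
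$\mathfrak J_{\boldsymbol\epsilon}>0$ depends only on $\boldsymbol\epsilon$.

\emph{Step 4: the choice of $c$.}
Put
\[
 \mathrm{Err}(c)=\sum_{\boldsymbol\epsilon}\sum_{|I|\le2m}\EE_{\boldsymbol\epsilon}
 \bigl|\PP_{\boldsymbol\epsilon}(E_c\mid p_I)-X^{-d}\mathfrak S(c)\mathfrak J(c,p_I)\bigr|.
\]
The probability that $u,v$ are not coprime is $\ll LH^{-d}$, and
$\mathfrak S(c)\ll L$. So \eqref{eq:L1} and Step~3 give
$\sum_{c\in\mathcal D}\mathrm{Err}(c)\to0$ as $H\to\infty$. On the other hand,
$\sum_{c\in\mathcal D}X^{-d}\mathfrak S(c)$ tends to a positive limit, coming from
$\vartheta=0$. Therefore some $c\in\mathcal D$ satisfies
$\mathrm{Err}(c)<\delta X^{-d}\mathfrak S(c)$. For this $c$ we have
$\mathfrak S(c)>0$. Comparing a general $I$ with $I=\emptyset$, we find that
$\PP_{\boldsymbol\epsilon}(E_c)>0$ and
\[
 \EE_{\boldsymbol\epsilon}\Bigl|\frac{\PP_{\boldsymbol\epsilon}(E_c\mid p_I)}
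 {\PP_{\boldsymbol\epsilon}(E_c)}-1\Bigr|=O(\delta).
\]
The average $\PP'$ of the measures $\PP_{\boldsymbol\epsilon}(\,\cdot\mid E_c)$ over all
$\boldsymbol\epsilon$ thus satisfies (b).
\end{proof}

The coefficients of $\mathbf Q$ may be arbitrarily large, so the errors in
Lemma~\ref{lem:count} cannot simply be neglected. We first discard exceptional tuples of
primes, as in the cleaning step of hypergraph regularity arguments. We then bound the
largest remaining coefficient by a small multiple of itself.

\begin{proof}[Proof of Proposition~\ref{prop:indep}]
Let $\beta>0$ be small, and apply Lemma~\ref{lem:count} with $\delta=\beta^{m+3}$. On the
finite support of $\PP$, define
$\mathbf W(p)=\mathbf Q(\langle a/c\rangle,\langle b/c\rangle)$. Call $p_I$ a
\emph{face} of $p$ if $|I|\le m$. By multilinearity, $\mathbf W$ is a sum of functions of
faces.

\emph{Good faces.} Call a face $p_I$ \emph{regular} if $\PP'(p_I)>0$ and, for each $J$
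with $|J|\le m$, the conditional laws of $(\mathbf s,p_J)$ given $p_I$ under $\PP$ and
$\PP'$ differ by at most $\beta$ in total variation. Let $\mathcal Z$ be the set of $p$
having an irregular face. By Lemma~\ref{lem:count}(b) and Markov's inequality,
$\PP(\mathcal Z)=O(\delta/\beta)\le\beta^{m+1}$. Call a face $p_I$ \emph{light} if
\[
 \PP(\mathcal Z\mid p_I)\le\beta^{m+1-|I|}.
\]
Light faces are regular, and the empty face is light. Call a face, or a full tuple $p$,
\emph{good} if all faces contained in it are light.

Let $p_I$ be a good face, and let $J\not\subset I$ with $|J|\le m$. Then $|I\cap J|<|J|$.
By independence and Markov's inequality,
\[
 \PP(p_J\text{ is not light}\mid p_I)\le
 \PP(\mathcal Z\mid p_{I\cap J})\,\beta^{-(m+1-|J|)}\le\beta .
\]
As $p_I$ is regular, summing over $J$ gives
\begin{equation}\label{eq:good}
 \PP'(p\text{ is not good}\mid p_I)=O(\beta).
\end{equation}
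Taking $I=\emptyset$ shows that good tuples $p$ exist.

\emph{The largest coefficient.} Consider all families $(\mathbf W_J)_{|J|\le m}$ such that
$\mathbf W(p)=\sum_J\mathbf W_J(p_J)$ for every good $p$. Choose one for which
$\mathcal M=\max_{J,p_J}|\mathbf W_J(p_J)|$ is least. Put
$\widetilde{\mathbf W}(p)=\sum_J\mathbf W_J(p_J)$ for all $p$.

Fix a good face $p_I$. The values $s$ of $\mathbf s$ compatible with $p_I$ form a large
grid, and each has conditional $\PP$-probability at least $2^{-2Nr}$. At a good point of
the support of $\PP'$, relation \eqref{eq:relation} for $z=a/c$ and
Lemma~\ref{lem:count}(a) give
$\mathbf f(x(\mathbf s))\cdot\widetilde{\mathbf W}=O(\delta\mathcal M)$. Hence, by
\eqref{eq:good}, the function
$1_{\mathbf s=s}\,\mathbf f(x(s))\cdot\widetilde{\mathbf W}$ has conditional
$\PP'$-expectation $O(\beta\mathcal M)$. It is a sum of functions of the pairs
$(\mathbf s,p_J)$, each of size $O(\mathcal M)$. By regularity we may therefore replace
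$\PP'$ by $\PP$. This gives
\[
 \mathbf f(x(s))\cdot\mathbf P(s)=O(\beta\mathcal M),\qquad\text{where }
 \mathbf P(s)=\EE[\widetilde{\mathbf W}\mid p_I,\ \mathbf s=s].
\]
The function $\mathbf P$ is polynomial of degree at most $m$ in each variable. To see
this, note that $\EE[\mathbf W_J\mid p_I,\boldsymbol\epsilon]$ is a polynomial in the
bits of the types $\epsilon_i$ with $i\in J\setminus I$. Each coordinate of $\mathbf s$ is
the sum of its own group of bits, and at most $m$ bits of each group occur. Finally, if
$N'$ uniform bits are conditioned to have sum $s'$, then a product of $h$ distinct ones has
mean $\binom{s'}h/\binom{N'}h$.

Property $(*)$ is the injectivity of finitely many linear maps between finite-dimensional
spaces, and these maps do not depend on $\delta$ or $H$. So
$\mathbf P(s)=O(\beta\mathcal M)$ on the grid. Averaging over $s$, we get
$\EE[\widetilde{\mathbf W}\mid p_I]=O(\beta\mathcal M)$ for every good face $p_I$.

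Since $\PP$ is a product measure, Hoeffding's decomposition reads
\[
 \widetilde{\mathbf W}=\sum_{|J|\le m}\mathbf W'_J,\qquad
 \mathbf W'_J(p_J)=\sum_{I\subset J}(-1)^{|J\setminus I|}\,\EE[\widetilde{\mathbf W}\mid p_I].
\]
Replace $\mathbf W'_J$ by zero on the faces that are not good. The new family still
represents $\mathbf W$ at good tuples, and its maximum is $O(\beta\mathcal M)$. By
minimality, $\mathcal M=O(\beta\mathcal M)$. For small $\beta$ this forces $\mathcal M=0$.
Thus $\mathbf W$ vanishes at the good tuples, and $\mathbf Q$ has a zero.
\end{proof}

\subsection{Regulators as sums of polylogarithms}

\begin{proposition}\label{prop:represent}
Let $\eta\in H^1(F,\QQ(m))$, and let $c_l\in\CC$ represent $R(\sigma_l\eta)$ for
$1\le l\le r$. There is $\xi=\sum n_i[z_i]\in\mathcal A_m$ with all $z_i\in F\cap U$ such
that, for every $l$,
\[
 \sum_in_i\Li_m(\sigma_lz_i)=c_l,\qquad \Lhat_m(\sigma_l\xi)=c_l\pmod{\QQ(m)}.
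\]
\end{proposition}

\begin{proof}
For $j\ge2$, let $S_j\subset\CC^r$ be the space of vectors congruent modulo $\QQ(j)^r$ to
the vector of regulators of a class in $H^1(F,\QQ(j))$. It is an extension of
$H^1(F,\QQ(j))$ by $\QQ(j)^r$, so $S_j\otimes\RR\to\CC^r$ is an isomorphism by
\eqref{eq:Borel}. Put $S_1=\QQ(1)^r$; then $S_1\otimes\RR\to\CC^r$ is injective. Define
linear maps on $\QQ[F\cap U]$ by
\begin{align*}
 \mu_0[z]&=\langle z\rangle^{m-1}\otimes\langle1-z\rangle\in\Sym^{m-1}V\otimes V,\\
 \mu_j[z]&=\langle z\rangle^{m-j}\otimes(\Li_j(\sigma_lz))_l\in\Sym^{m-j}V\otimes\CC^r
 \qquad(1\le j\le m).
\end{align*}
Let $\mathcal N_j$ be the common kernel of $\mu_0,\dots,\mu_j$.

Let $2\le j\le m$, let $\xi\in\mathcal N_{j-1}$, and let $P$ be a product of $m-j$ rational
linear forms on $V$. We claim that
\begin{equation}\label{eq:claim}
 P\xi\in\mathcal A_j,\qquad\Lhat_j(\sigma_l(P\xi))=\Li_j(\sigma_l(P\xi))\pmod{\QQ(j)}.
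\end{equation}
In \eqref{eq:Lhat}, the term of index $h\ge1$ sums to zero because $\mu_{j-h}\xi=0$, and
the last term does so because $\mu_0\xi=0$. This gives the second assertion. The first
follows from $\mu_0\xi=0$ if $j=2$. If $j>2$ and $P'$ is a linear form, then
$P'P\xi\in\mathcal A_{j-1}$ by induction. Its enhanced values vanish since
$\mu_{j-1}\xi=0$, so it lies in $\mathcal C_{j-1}$ by Proposition~\ref{prop:BD}. This
proves \eqref{eq:claim}.

By \eqref{eq:claim} and Proposition~\ref{prop:BD},
\[
 \mu_j(\mathcal N_{j-1})\subset\Sym^{m-j}V\otimes S_j .
\]
This also holds for $j=1$, because $\Li_1(z)\equiv-\ell(1-z)$ modulo $\QQ(1)$. Extend the
maps $\mu_j$ to $\RR[F\cap U]$ by $\RR$-linearity, after tensoring the target of $\mu_0$
with $\RR$. Since $S_j\otimes\RR$ injects into $\CC^r$, induction on $j$ shows that the
common kernel of the extended maps $\mu_0,\dots,\mu_j$ is $\mathcal N_j\otimes\RR$.

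It suffices to show that $\mu_m:\mathcal N_{m-1}\to S_m$ is onto. If not, a nonzero real
linear form on $\CC^r$ vanishes on $\mu_m(\mathcal N_{m-1}\otimes\RR)$. Its composite with
$\mu_m$ then factors through $(\mu_0,\dots,\mu_{m-1})$ on $\RR[F\cap U]$. Evaluating on the
symbols $[z]$, we obtain a relation \eqref{eq:relation} in which the components of
$\mathbf f$ are
\[
 1,\qquad\im\Li_1(x_l),\qquad\re\Li_j(x_l),\quad\im\Li_j(x_l)\qquad(2\le j\le m,\ 1\le l\le r).
\]
Here $\re\Li_1(\sigma_lz)=-\log|1-\sigma_lz|$ is linear in $\langle1-z\rangle$, and has
been absorbed into the coefficient of $1$. The coefficients of $\re\Li_m(x_l)$ and
$\im\Li_m(x_l)$ are constants, not all zero. So $\mathbf Q$ has no zero.

The functions $\log x,\Li_1(x),\Li_2(x),\dots$ are algebraically independent over $\CC$
\cite{MPH}. Treating the $x_l$ and $\bar x_l$ as independent variables, we see that their
real and imaginary parts at $x_1,\dots,x_r$ are algebraically independent. Hence
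$\mathbf f$ satisfies the hypothesis of Proposition~\ref{prop:indep}, and we have a
contradiction.
\end{proof}

\section{Descent and proofs of the main theorems}\label{sec:descent}

We return to the notation of Sections~\ref{sec:zeta} and~\ref{sec:eis}. The class
$\xi(\fa)$ is determined by its \'etale realizations, and these are defined algebraically.
We use this to find its Galois conjugates and its restrictions at $T$.

\subsection{Reciprocity and congruences}

We regard all classes as elements of the union of the groups $H^1(L,\ZZ(m))$ over the
number fields $L\subset\CC$.

\begin{proposition}\label{prop:recip}
The class $\xi(\fa)$ depends only on $A$; call it $\xi(A)$. It lies in $H^1(F,\ZZ(m))$, and
$\gamma^{-1}\xi(A)=\xi(A\gamma)$ for all $\gamma\in G$.
\end{proposition}

\begin{proof}
The full Tate module of $E$ is $\widehat\fa=\fa\otimes\widehat\ZZ$. Consider the triple
formed by $E$, its $\cO_K$-action, and the class of $x_0$ in
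$\widehat\fa/\ff\widehat\fa$. It determines the isogeny $E'\to E$, whose image on Tate
modules is $\fc\widehat\fa$. It also determines $\phi'$, $\theta$ and, through the Weil
pairing, $\lambda$. The integer $N'$ does not depend on $\fa$. So the torsor
$\lambda_*\cK_y$ is functorial in the triple, also for isomorphisms of base fields. By
Proposition~\ref{prop:class} and \eqref{eq:cl}, isomorphic triples give the same class, and
conjugate triples give conjugate classes. Two ideals in $A^{-1}$ give isomorphic triples.
This proves the first assertion.

Let $\sigma\in\operatorname{Aut}(\CC/K)$ restrict to $\gamma^{-1}$ on $F$. Choose a finite
idele $s$ whose arithmetic Artin symbol is $\sigma|_{K^{\mathrm{ab}}}$. After multiplying
$s$ by an element of $K^\times$, we may assume that $s\equiv1\pmod\ff$ and that
$\fa'=s^{-1}\fa$ is integral. The ray class of the ideal $(s)$ is then $\gamma$, so
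$\fa'\in(A\gamma)^{-1}$. By the main theorem of complex multiplication
\cite[Theorem~5.4]{Shimura}, there is an $\cO_K$-linear isomorphism
$E^\sigma(\CC)\simeq\CC/\fa'$ under which $\sigma$ acts on Tate modules as multiplication
by $s^{-1}$. Since $s^{-1}x_0\equiv1\pmod\ff$, the conjugate triple is the triple attached
to $\fa'$. Thus $\sigma\xi(A)=\xi(A\gamma)$. Taking $\gamma=1$ and using Galois descent, we
get $\xi(A)\in H^1(F,\ZZ(m))$.
\end{proof}

\begin{proposition}\label{prop:cong}
The class $\xi(A)$ is trivial at $T$.
\end{proposition}

\begin{proof}
Let $\mathfrak P$ be a prime of $\overline\QQ$ above $\fc\in T$, and let $p\ne c=N(\fc)$.
We use this $\fc$ in \S\ref{sec:kummer}. After enlarging $L$, the CM curve $E'$ has good
reduction at $\mathfrak P$. Its subgroup $C=E'[\fc]$ has order $c$. The reduction of $C$ is
infinitesimal, because $\fc$ acts as zero on the tangent space modulo $\mathfrak P$. So the
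reduction of $\theta$ has trivial divisor. It is a constant fixed by $[2]_*$ and $[3]_*$,
and hence equals $1$.

It follows that $u_b\equiv1\pmod{\mathfrak P}$ for all $b\ne0$. Each $u_b$ therefore has a
unique $p^j$th root congruent to $1$. These roots are compatible as $j$ varies. They define
a point of $\cK_y$ fixed by the decomposition group of $\mathfrak P$ over $L$. So
$\cl_p(\xi(A))$ vanishes over $L_{\mathfrak P}$. Restriction from $F_{\mathfrak P}$ to a
finite extension is injective on $H^1(\cdot,\ZZ_p(m))$, because $\ZZ_p(m)$ has no nonzero
invariants over any such extension. Hence the class vanishes over $F_{\mathfrak P}$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\xi_T=\xi(1)$ be the class attached to the trivial ray class. It is trivial at $T$ by
Proposition~\ref{prop:cong}. By Proposition~\ref{prop:recip} we have
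$\gamma^{-1}\xi_T=\xi(\gamma)$, and Proposition~\ref{prop:class} gives its regulator.

By \eqref{eq:Borel}, two solutions differ by a torsion class that is trivial at $T$. Given
$p$, choose $\mathfrak P$ above $T$ and prime to $p$. The torsion subgroup of
$H^1(F,\ZZ_p(m))$ is $H^0(F,\QQ_p/\ZZ_p(m))$, and the same holds over $F_{\mathfrak P}$. So
this subgroup injects into $H^1(F_{\mathfrak P},\ZZ_p(m))$. By \eqref{eq:cl}, the difference
has trivial $p$-part for every $p$, and is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The second Chern class identifies $K_3^{\mathrm{ind}}(F)$ with $H^1(F,\ZZ(2))$
\cite[Chapter~VI]{Weibel}. Under this identification $R$ is Beilinson's Chern class, which is
the Cheeger--Chern--Simons class up to sign \cite{Brylinski,DHZ}. Zickert
\cite[Theorem~1.1]{Zickert} gives a Galois equivariant isomorphism
$K_3^{\mathrm{ind}}(F)\simeq\widehat{\mathcal B}(F)$, under which the latter class is
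$\widehat R$ \cite[\S\S2 and 4]{Zickert}. We take for $\beta_T$ the image of $\pm\xi_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose any set $T$ as in the introduction. The element
$\Delta_T=w\prod_{\fc\in T}(1-N(\fc)^m[\fc])$ is invertible in $\QQ[G]$, since no character of
$G$ vanishes on it. Put $\eta=\Delta_T^{-1}\xi_T\in H^1(F,\QQ(m))$. Consider the two functions
\[
 \gamma\longmapsto R(\gamma^{-1}\eta),\qquad
 \gamma\longmapsto(2\pi i)^{m-1}\Lambda_1(1-m,\gamma)
\]
from $G$ to $\CC/\QQ(m)$. By Theorem~\ref{thm:B} and \eqref{eq:smooth}, they have the same
convolution with $\Delta_T$. So they are equal.

The embeddings $\gamma^{-1}$, for $\gamma\in G$, represent the complex places of $F$. Apply
Proposition~\ref{prop:represent} to $\eta$ and the numbers $(2\pi i)^{m-1}\lambda_\gamma$. We
obtain $\xi\in\mathcal A_m$, with all conjugates of its arguments in the open unit disc, which
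satisfies \eqref{eq:exact} and
$\Lhat_m(\gamma^{-1}\xi)=(2\pi i)^{m-1}\Lambda_1(1-m,\gamma)$ for all $\gamma$. Since
$\gamma^{-1}\xi_\sigma=(\sigma\gamma)^{-1}\xi=\xi_{\sigma\gamma}$, this is \eqref{eq:A}. The
class of $\xi$ is unique by Proposition~\ref{prop:BD}.
\end{proof}

\end{document}
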